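\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bB}{\mathcal{B}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\iI}{\mathcal{I}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diam}{diam}

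\begin{document}

\title[The Grothendieck property of spaces of operators]{Density ideals and the Grothendieck property of the spaces of operators on $\ell_p$ and $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $1<p<\infty$, $p\neq2$, the spaces $\bB(\ell_p)$ and $\bB(L_p)$ of bounded operators, as well as the Calkin algebra of $\ell_p$, have quotients isomorphic to $c_0$. In particular, they do not have the Grothendieck property. This answers in the negative the question whether $\bB(X)$ has this property for $X=\ell_p$ or, more generally, for every super-reflexive space $X$. The main tool is an operator from $\bB(\ell_p)$ into the space of bounded sequences converging to $0$ along a density ideal. We also prove that if $\bB(\ell_2(X))$ has the quantitative Grothendieck property, then $X$ is isomorphic to a Hilbert space.
\end{abstract}

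\maketitle

\section{Introduction}

For Banach spaces $X$ and $Y$ we write $\bB(X,Y)$ for the space of bounded operators from $X$ to $Y$. We put $\bB(X)=\bB(X,X)$ and denote by $\kK(X)$ the ideal of compact operators (further notation is explained in Section \ref{sec:prelim}). This paper concerns the following classical notion.

\begin{definition}
A Banach space $E$ has the \textit{Grothendieck property} if every weak* convergent sequence in $E^*$ is weakly convergent.
\end{definition}

The property passes to quotients and fails for $c_0$. Apart from reflexive spaces, it is enjoyed by $\ell_\infty$ (Grothendieck \cite{Gro53}), by $H^\infty$ (Bourgain \cite{Bou83}), and by all von Neumann algebras, so in particular by $\bB(\ell_2)$ (Pfitzner \cite{Pfi94}).

A problem going back to the monograph of Diestel and Uhl \cite{DU77} asked whether $\bB(X)$ has the Grothendieck property for every reflexive space $X$. Kania \cite{Kan13} showed that this fails for $X=\big(\bigoplus_n\ell_1^n\big)_{\ell_p}$, and Beanland, Kania, and Laustsen \cite{BKL19} obtained the same conclusion for the Tsirelson and Baernstein spaces. These arguments use copies of the spaces $\ell_1^n$ in $X$ to produce a complemented copy of $\big(\bigoplus_n\ell_1^n\big)_{\ell_\infty}$ in $\bB(X)$. They leave open the case of super-reflexive spaces, the basic instances being $\ell_p$ and $L_p=L_p[0,1]$; see \cite{BKL19} and the survey of Gonz\'alez and Kania \cite{GK21}. A related problem was recently solved in the positive by Li, Luo, Wu, and Zhou \cite{LLWZ}, who proved that $\ell_\infty(X)$ has the Grothendieck property whenever $X$ is super-reflexive. As far as we know, the question about $\bB(\ell_p)$ has not been decided for any $p\in(1,\infty)$ other than $2$.

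Our first main theorem answers it for all these exponents.

\begin{maintheorem}\label{thm:A}
Let $1<p<\infty$, $p\neq2$. Then each of the spaces $\bB(\ell_p)$, $\bB(\ell_p)/\kK(\ell_p)$, and $\bB(L_p)$ has a quotient isomorphic to $c_0$. Consequently, none of them has the Grothendieck property.
\end{maintheorem}

It follows that, unlike C*-algebras, the algebras $\bB(\ell_p)$ and $\bB(L_p)$ also fail Pe\l czy\'nski's property (V), see Corollary \ref{cor:V}. The method applies to many other spaces of operators.

\begin{maintheorem}\label{thm:B}
Each of the following spaces has a quotient isomorphic to $c_0$:
\begin{enumerate}
\item $\big(\bigoplus_n\bB(\ell_p^n)\big)_{\ell_\infty}$, where $1\le p\le\infty$ and $p\neq2$;
\item $\bB(X)$, where $X$ contains a complemented copy of $\big(\bigoplus_n\ell_p^n\big)_Z$ for some $p$ as in (1) and some space $Z$ with a normalized $1$-unconditional basis;
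\item $\bB(L_p,L_r)$, where $1\le r\le p<2$ or $2<r\le p<\infty$.
\end{enumerate}
\end{maintheorem}

For $1<p<\infty$, $p\neq2$, item (2) covers e.g. all infinite-dimensional spaces $L_p(\mu)$, the Schatten class $S_p$, and the space $\big(\bigoplus_n\ell_p^n\big)_{\ell_2}$.

Our last result requires no assumption on the structure of $X$. It concerns the following strengthening of the Grothendieck property, introduced by Bendov\'a \cite{Ben14}.

\begin{definition}
For a bounded sequence $\langle\varphi_n\rangle$ in $E^*$ put
\[\delta_w\langle\varphi_n\rangle=\sup_{x^{**}\in B_{E^{**}}}\limsup_{m,n\to\infty}|x^{**}(\varphi_m-\varphi_n)|,\qquad
\delta_{w^*}\langle\varphi_n\rangle=\sup_{x\in B_E}\limsup_{m,n\to\infty}|(\varphi_m-\varphi_n)(x)|.\]
The space $E$ has the \textit{quantitative Grothendieck property} if there is $c\ge1$ such that $\delta_w\langle\varphi_n\rangle\le c\,\delta_{w^*}\langle\varphi_n\rangle$ for all such sequences.
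\end{definition}

Kruli\v{s}ov\'a \cite{Kru17} quantified Pfitzner's theorem, showing that von Neumann algebras have this stronger property. We prove the following converse.

\begin{maintheorem}\label{thm:C}
Let $X$ be a complex Banach space. If $\bB(\ell_2(X))$ has the quantitative Grothendieck property, then $X$ is isomorphic to a Hilbert space.
\end{maintheorem}

The proofs consist of three steps, which we now describe.

\medskip

The first step has a parallel in the work of Sobota and \.Zuchowski \cite{SZ25} on Boolean algebras generated by ideals on a countable set. Their guiding idea is that the failure of the Nikodym property of such an algebra, which is a statement about arbitrary signed measures, is detected by a sequence of \textit{non-negative, disjointly supported} measures tending to $0$ on each member of the ideal. After normalization such a sequence also rules out the Grothendieck property. Using results of Marciszewski and Sobota \cite{MS24}, they obtain many Borel algebras without the latter property from density ideals.

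We work with spaces which have no order structure. We fix a density ideal $\iI$ on a countable subset $\Omega$ of the circle $\T$, and look for an operator from a given space $E$ into $\ell_\infty(\Omega)$ all of whose values converge to $0$ along $\iI$. The non-negative measures defining $\iI$ then pull back to a weak* null sequence in $E^*$. The outcome is Theorem \ref{thm:criterion}: $E$ has a quotient isomorphic to $c_0$ as soon as it admits an operator into the Riemann integrable functions on $\T$ such that the image of the unit ball contains all normalized continuous positive definite functions. Our functionals are generalized Riemann sums, so this step is also close to Schachermayer's theorem \cite{Sch82} that the algebra of Jordan measurable sets lacks the Grothendieck property.

The second step is a sufficient condition for Riemann integrability, expressed in terms of arithmetic progressions (Proposition \ref{prop:osc}). Its idea is due to Lebedev and Olevskii \cite{LO94}, \cite{LO06}. They used progressions following a prescribed pattern to show that, for $p\neq2$, a Fourier multiplier of $L_p$ agrees almost everywhere with an almost everywhere continuous function. We need a quantitative version for several functions, and we prove it in full.

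In the third step we assign a function on $\T$ to an \textit{arbitrary} operator on $\ell_p$. This function is a weak* limit of the diagonals of finite blocks of the operator, written in the Fourier bases. Comparing the Dirichlet kernels with the Rudin--Shapiro polynomials, we show that for $p<2$ it satisfies the condition from the second step (Theorem \ref{thm:symbol}).

\medskip

Section \ref{sec:prelim} fixes the notation. The three steps are carried out in Sections \ref{sec:ideal}, \ref{sec:ap}, and \ref{sec:symbols}, and the last of these also contains the proofs of Theorems \ref{thm:A} and \ref{thm:B}. Theorem \ref{thm:C} is proved in Section \ref{sec:quant}. Section \ref{sec:questions} lists some remaining questions.

\section{Preliminaries}\label{sec:prelim}

The closed unit ball of a Banach space $E$ is denoted by $B_E$. We work with complex scalars. Theorems \ref{thm:A} and \ref{thm:B} hold for real scalars as well, as explained after their proofs.

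By $\PP$ we denote the set of all primes, and we fix a free ultrafilter $\uU$ on $\PP$. Sequences indexed by $\PP$ are taken in increasing order.

The circle $\T=\mathbb{R}/\Z$ carries its Haar probability measure $\lambda$. For $t\in\T$ let $|t|$ be the distance from $t$ to $0$, and for $0<\rho\le1/2$ let $I(t,\rho)=\{s\in\T\colon|s-t|<\rho\}$. For $k\in\Z$ we put $e_k(t)=\exp(2\pi ikt)$. For a probability measure $\nu$ on $\Z$ let $\widehat\nu=\sum_{d\in\Z}\nu(\{d\})e_d$, and set
\[\pP=\big\{\widehat\nu\colon\ \nu\text{ is a probability measure on }\Z\big\}.\]

The Dirichlet kernel $D_n=\sum_{k=0}^{n-1}e_k$ satisfies $|D_n(t)|\le\min\big(n,1/(2|t|)\big)$. Hence $\|D_n\|_p=O(n^{1-1/p})$ for $p>1$, and so
\begin{equation}\label{eq:dirichlet}
\lim_{n\to\infty}\|D_n\|_p/\sqrt n=0\qquad\text{for }1\le p<2.
\end{equation}
By the Rudin--Shapiro theorem \cite{Rud59}, if $n$ is a power of $2$, then there are signs $\eps_0,\dots,\eps_{n-1}\in\{-1,1\}$ with
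\begin{equation}\label{eq:rs}
\Big\|\sum_{k=0}^{n-1}\eps_ke_k\Big\|_\infty\le\sqrt{2n}.
\end{equation}

Let $M\colon\T\to\C^n$ be bounded and measurable. For an open arc $I$ let $\ran(M,I)$ be the essential range of $M$ on $I$, which is a non-empty compact set. The \textit{essential cluster set} of $M$ at $t$ is
\[C(M,t)=\bigcap_{\rho>0}\ran\big(M,I(t,\rho)\big).\]
For scalar-valued $M$ we put
\[\osc(M,t)=\diam C(M,t)=\inf_{\rho>0}\diam\ran\big(M,I(t,\rho)\big),\qquad
\osc(M)=\operatorname*{ess\,sup}_{t\in\T}\osc(M,t).\]
The function $t\mapsto\osc(M,t)$ is upper semicontinuous and depends only on the class of $M$ in $L_\infty(\T)$. The condition $\osc(M)=0$ is the form of Riemann integrability that we will use.

\section{A density ideal and quotients isomorphic to $c_0$}\label{sec:ideal}

In this section we obtain a criterion for a Banach space to fail the Grothendieck property. For $q\in\PP$ let
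\[\Omega_q=\{j/q\colon\ 0<j<q\}\subseteq\T,\]
and let $\mu_q$ be the uniform probability measure on $\Omega_q$. The sets $\Omega_q$ are pairwise disjoint, so
\[\iI=\Big\{A\subseteq\Omega\colon\ \lim_{q\to\infty}\mu_q(A)=0\Big\}\]
is a density ideal on the countable set $\Omega=\bigcup_{q\in\PP}\Omega_q$.

For $M\in L_\infty(\T)$ let $A_\rho M(s)$ denote the mean value of $M$ on $I(s,\rho)$. We define an operator $J\colon L_\infty(\T)\to\ell_\infty(\Omega)$ and functionals $R_q\in L_\infty(\T)^*$ by
\[JM(s)=\lim_{N\to\uU}A_{1/N}M(s)-A_{1/q}M(s)\quad(s\in\Omega_q),\qquad R_q(M)=\int JM\,d\mu_q.\]
Note that $\|J\|\le2$ and $\|R_q\|\le2$.

\begin{lemma}\label{lem:null}
If $M\in L_\infty(\T)$ and $\eta>\osc(M)$, then $\{s\in\Omega\colon|JM(s)|>\eta\}\in\iI$. Consequently,
\[\limsup_{q\to\infty}|R_q(M)|\le\osc(M).\]
\end{lemma}
\begin{proof}
The set $F=\{t\in\T\colon\osc(M,t)\ge\eta\}$ is closed and null. Given $\gamma>0$, choose an open set $V\supseteq F$ with $\lambda(\overline V)<\gamma$. The compact set $\T\setminus V$ is covered by open arcs $I$ with $\diam\ran(M,I)<\eta$. Hence there is $\rho>0$ such that $\diam\ran(M,I(t,\rho))<\eta$ for all $t\in\T\setminus V$.

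Let $q>1/\rho$ and $s\in\Omega_q\setminus V$. Both terms in the definition of $JM(s)$ lie in the closed convex hull of $\ran(M,I(s,\rho))$, so $|JM(s)|\le\eta$. The measures $\mu_q$ converge to $\lambda$ on continuous functions, and therefore
\[\limsup_{q\to\infty}\mu_q\big(\{|JM|>\eta\}\big)\le\limsup_{q\to\infty}\mu_q(\overline V)\le\lambda(\overline V)<\gamma.\]
This proves the first assertion. The second follows from the estimate
\[|R_q(M)|\le\eta+2\|M\|_\infty\,\mu_q\big(\{|JM|>\eta\}\big).\qedhere\]
\end{proof}

The next lemma shows that the values $R_q(M)$ can nevertheless be prescribed almost freely, even for $M\in\pP$. This is the reason for using prime denominators.

\begin{lemma}\label{lem:lift}
Let $\langle\alpha_q\colon q\in\PP\rangle$ be a finitely supported sequence in $[0,1]$ and let $\gamma>0$. Then there is $M\in\pP$ such that $|R_q(M)-\alpha_q|\le\gamma$ for every $q\in\PP$.
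\end{lemma}
\begin{proof}
Let $S\subseteq\PP$ be a non-empty finite set outside of which $\alpha_q=0$, and put $L=\prod_{q\in S}q$. The subgroup $H$ of $\T$ of order $L$ is the direct sum of the groups $H_q=\Omega_q\cup\{0\}$, $q\in S$. Define $c\colon H\to[0,1]$ by
\[c\Big(\sum_{q\in S}s_q\Big)=\prod_{q\in S}\Big(\alpha_q+(1-\alpha_q)1_{\{0\}}(s_q)\Big)\qquad(s_q\in H_q).\]
Then $c(0)=1$, and $c=\alpha_q$ on $\Omega_q$ for $q\in S$. Each factor has non-negative Fourier coefficients on $H_q$, so $\sum_{s\in H}c(s)e_{-d}(s)\ge0$ for every $d\in\Z$.

Fix $0<w<1/(2L)$ with $4Lw\le\gamma$, and set
\[\Lambda(t)=\max(0,1-|t|/w),\qquad M(t)=\sum_{s\in H}c(s)\Lambda(t-s).\]
The summands have disjoint supports. Thus $0\le M\le1$, $M=c$ on $H$, and $\int M\,d\lambda\le Lw$. Moreover, $M(t)=0$ unless $|Lt|<Lw$. The Fourier coefficients of $\Lambda$ are non-negative and summable, hence so are those of $M$. Their sum is $M(0)=1$, and so $M\in\pP$.

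As $M$ is continuous, we have
\[R_q(M)=\int M\,d\mu_q-\int A_{1/q}M\,d\mu_q.\]
The arcs $I(s,1/q)$, $s\in\Omega_q$, cover each point at most twice, whence
\[\tag{$*$}0\le\int A_{1/q}M\,d\mu_q\le\frac q{q-1}\int M\,d\lambda\le2Lw.\]
If $q\in S$, then $\int M\,d\mu_q=\alpha_q$. If $q\notin S$, then $\alpha_q=0$ and multiplication by $L$ permutes $\Omega_q$, so
\[0\le\int M\,d\mu_q\le\mu_q\big(\{s\colon|s|<Lw\}\big)\le\frac{2qLw}{q-1}\le4Lw.\]
In both cases ($*$) gives $|R_q(M)-\alpha_q|\le4Lw\le\gamma$.
\end{proof}

The two lemmas yield the announced criterion.

\begin{theorem}\label{thm:criterion}
Let $E$ be a Banach space, $\delta\ge0$, and $S\colon E\to L_\infty(\T)$ a bounded operator such that:
\begin{enumerate}
\item[(a)] $\osc(Sx)\le\delta\|x\|$ for every $x\in E$,
\item[(b)] $\pP\subseteq S[B_E]$.
\end{enumerate}
Then the functionals $\varphi_q=R_q\circ S$ satisfy $\delta_{w^*}\langle\varphi_q\rangle\le2\delta$ and $\delta_w\langle\varphi_q\rangle\ge1$. If $\delta=0$, then the operator $Qx=\langle\varphi_q(x)\colon q\in\PP\rangle$ maps $E$ onto $c_0(\PP)$.
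\end{theorem}
\begin{proof}
By (a) and Lemma \ref{lem:null} we have $\limsup_q|\varphi_q(x)|\le\delta\|x\|$. This gives the first inequality, and shows that $Q$ takes values in $c_0(\PP)$ if $\delta=0$.

By (b) and Lemma \ref{lem:lift}, the closure of $Q[B_E]$ in $\ell_\infty(\PP)$ contains every finitely supported sequence in $[0,1]$. Since $B_{E^{**}}$ is weak* compact, every sequence in $[0,1]$ is then of the form $\langle x^{**}(\varphi_q)\rangle$ with $x^{**}\in B_{E^{**}}$. Taking the sequence $0,1,0,1,\ldots$, we get $\delta_w\langle\varphi_q\rangle\ge1$.

Finally, the closure of $Q[B_E]$ is absolutely convex, so it contains $\frac14B_{c_0(\PP)}$. If $\delta=0$, then $Q$ is therefore onto $c_0(\PP)$, by the successive approximation argument from the Open Mapping Theorem.
\end{proof}

\section{Arithmetic progressions and oscillation}\label{sec:ap}

We now develop a way of verifying condition (a) of Theorem \ref{thm:criterion}, following the idea of Lebedev and Olevskii \cite{LO94}, \cite{LO06}. Throughout, the index $k$ runs over $\{0,\dots,n-1\}$.

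\begin{lemma}\label{lem:pattern}
Let $F,E_0,\dots,E_{n-1}\subseteq\T$ be measurable and $\lambda(F)>0$. Assume that every neighborhood of every point of $F$ meets each $E_k$ in a set of positive measure. Then the set
\[\big\{(a,h)\in\T^2\colon\ a+kh\in E_k\text{ for every }k\big\}\]
has positive measure.
\end{lemma}
\begin{proof}
For measurable sets $A_0,\dots,A_{n-1}$ put
\[W(A_0,\dots,A_{n-1})=\iint\prod_k1_{A_k}(a+kh)\,da\,dh.\]
The function $h\mapsto\lambda\big(\bigcap_k(F-kh)\big)$ is continuous and positive at $0$, so $W(F,\dots,F)>0$. It is thus enough to show that if $W(A_0,\dots,A_{n-1})>0$ and $A_j=F$, then $W$ remains positive when $A_j$ is replaced by $E_j$.

Substituting $x=a+jh$, we get $W(A_0,\dots,A_{n-1})=\int_Fg\,d\lambda$, where
\[g(x)=\int\prod_{k\neq j}1_{A_k}\big(x+(k-j)h\big)\,dh.\]
For $k\neq j$ the map $h\mapsto(k-j)h$ preserves $\lambda$, so
\[|g(x)-g(x')|\le\sum_{k\neq j}\lambda\big((A_k-x)\mathbin{\triangle}(A_k-x')\big).\]
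Hence $g$ is continuous. It is positive at some point of $F$, and so on a neighborhood of that point. This neighborhood meets $E_j$ in a set of positive measure, whence $\int_{E_j}g\,d\lambda>0$, as required.
\end{proof}

\begin{proposition}\label{prop:osc}
Let $M_0,\dots,M_{n-1}\in L_\infty(\T)$, $\eps_0,\dots,\eps_{n-1}\in\{-1,1\}$, and $\delta\ge0$. Assume that
\[\tag{$*$}\Big|\sum_k\eps_kM_k(a+kh)\Big|\le\delta\]
for almost all $(a,h)\in\T^2$. Then $\osc\big(\sum_kM_k\big)\le2\delta$.
\end{proposition}
\begin{proof}
Choose bounded Borel representatives, and put $\mathbf M=(M_0,\dots,M_{n-1})$ and $M=\sum_kM_k$. Equip $\C^n$ with the maximum norm and let $\Sigma(v)=\sum_kv_k$. For every open arc $I$ we have $\ran(M,I)=\Sigma[\ran(\mathbf M,I)]$. By compactness, $C(M,t)=\Sigma[C(\mathbf M,t)]$ for every $t$.

Consider the countably many triples $(v^{1},v^{-1},\eta)$ such that $v^{\pm1}\in(\mathbb{Q}+i\mathbb{Q})^n$, $\eta$ is a positive rational, and
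\[\tag{$**$}|\Sigma(v^{1})-\Sigma(v^{-1})|>2\delta+2n\eta.\]
For such a triple let $E^{\pm1}=\{t\colon\|\mathbf M(t)-v^{\pm1}\|<\eta\}$. Let $F$ be the closed set of those points all of whose neighborhoods meet both $E^1$ and $E^{-1}$ in sets of positive measure.

If $\osc(M,t)>2\delta$, then for some triple both open balls with centers $v^{\pm1}$ and radius $\eta$ meet $C(\mathbf M,t)$, and then $t$ belongs to the corresponding set $F$. It therefore suffices to prove that $\lambda(F)=0$ for every triple.

Suppose that $\lambda(F)>0$. By Lemma \ref{lem:pattern} there is a pair $(a,h)$ satisfying ($*$) and such that $a+kh\in E^{\eps_k}$ for every $k$. There is also such a pair with $E^{-\eps_k}$ in place of $E^{\eps_k}$. Consequently,
\[\Big|\sum_k\eps_kv_k^{\eps_k}\Big|\le\delta+n\eta\qquad\text{and}\qquad\Big|\sum_k\eps_kv_k^{-\eps_k}\Big|\le\delta+n\eta.\]
Since $\eps_k\big(v_k^{\eps_k}-v_k^{-\eps_k}\big)=v_k^{1}-v_k^{-1}$ for every $k$, these two inequalities contradict ($**$).
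\end{proof}

\section{Symbols of operators}\label{sec:symbols}

In this section we construct operators to which Theorem \ref{thm:criterion} applies. For $N\in\PP$ let $\Z_N=\Z/N\Z$ carry the uniform probability measure, and let $L_p^N=L_p(\Z_N)$. This space is isometric to $\ell_p^N$. We write
\[\langle f,g\rangle=\frac1N\sum_{z\in\Z_N}f(z)\overline{g(z)},\qquad\chi_j(z)=\exp(2\pi ijz/N),\qquad f_y(z)=f(z+y).\]
For $1\le p\le2$ set
\[\mM_p=\Big(\bigoplus_{N\in\PP}\bB(L_p^N,L_1^N)\Big)_{\ell_\infty}.\]
For $T=\langle T_N\colon N\in\PP\rangle\in\mM_p$ and $j\in\Z_N$ put $m_N^T(j)=\langle T_N\chi_j,\chi_j\rangle$. Then $|m_N^T(j)|\le\|T\|$.

\begin{definition}
The \textit{symbol} of $T\in\mM_p$ is the function $\sigma(T)\in L_\infty(\T)$ such that
\[\int\sigma(T)\,\psi\,d\lambda=\lim_{N\to\uU}\frac1N\sum_{j\in\Z_N}m_N^T(j)\,\psi(j/N)\qquad\text{for every }\psi\in C(\T).\]
\end{definition}

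The right-hand side has modulus at most $\|T\|\,\|\psi\|_1$. Hence $\sigma\colon\mM_p\to L_\infty(\T)$ is a well-defined linear contraction. Clearly, $\sigma(T)=0$ if $\|T_N\|\to0$.

For a probability measure $\nu$ on $\Z$ define $K^\nu=\langle K_N^\nu\colon N\in\PP\rangle$ by
\[K_N^\nu f=\sum_{d\in\Z}\nu(\{d\})f_d.\]
Each $K_N^\nu$ is an average of translations, so it is a contraction on $L_p^N$. Since $K_N^\nu\chi_j=\widehat\nu(j/N)\chi_j$, we have
\begin{equation}\label{eq:conv}
\sigma(K^\nu)=\widehat\nu.
\end{equation}

Estimates along progressions in the groups $\Z_N$ pass to the symbols in the following way.

\begin{lemma}\label{lem:transfer}
Let $T^0,\dots,T^{n-1}\in\mM_p$ and $\eps_0,\dots,\eps_{n-1}\in\{-1,1\}$. Assume that
\[\limsup_{N\to\infty}\ \max_{a,h\in\Z_N,\ h\neq0}\Big|\sum_k\eps_km_N^{T^k}(a+kh)\Big|\le\delta.\]
Then $\osc\big(\sum_k\sigma(T^k)\big)\le2\delta$.
\end{lemma}
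\begin{proof}
Put $M_k=\sigma(T^k)$, and let $\psi\ge0$ be a continuous function with integral $1$. Given $a,h\in\T$, choose $a_N,h_N\in\Z_N$ with $h_N\neq0$, $a_N/N\to a$, and $h_N/N\to h$. By the uniform continuity of $\psi$,
\begin{align*}
(\psi*M_k)(a+kh)&=\lim_{N\to\uU}\frac1N\sum_{j\in\Z_N}m_N^{T^k}(j)\,\psi\Big(\frac{a_N+kh_N-j}N\Big)\\
&=\lim_{N\to\uU}\frac1N\sum_{l\in\Z_N}\psi(l/N)\,m_N^{T^k}(a_N-l+kh_N).
\end{align*}
Multiplying by $\eps_k$ and summing over $k$, we get $\big|\sum_k\eps_k(\psi*M_k)(a+kh)\big|\le\delta$ for all $a,h\in\T$.

Now let $\psi$ run through the Fej\'er kernels. Then $\psi*M_k\to M_k$ in $L_1(\T)$. Each map $(a,h)\mapsto a+kh$ sends the Haar measure of $\T^2$ to $\lambda$, so $\big|\sum_k\eps_kM_k(a+kh)\big|\le\delta$ almost everywhere on $\T^2$. It remains to apply Proposition \ref{prop:osc}.
\end{proof}

The next theorem is the only point where the assumption $p\neq2$ is used.

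\begin{theorem}\label{thm:symbol}
If $1\le p<2$, then $\osc(\sigma(T))=0$ for every $T\in\mM_p$.
\end{theorem}
\begin{proof}
Let $n$ be a power of $2$ and let $\eps_0,\dots,\eps_{n-1}$ be as in \eqref{eq:rs}. Fix a prime $N>n$ and $a,h\in\Z_N$ with $h\neq0$. Put
\[f=\sum_k\chi_{a+kh},\qquad g=\sum_k\eps_k\chi_{a+kh}.\]
The frequencies $a+kh$ are pairwise distinct, and $(\chi_j)_y=\chi_j(y)\chi_j$. By the orthogonality of characters,
\[\sum_k\eps_km_N^T(a+kh)=\frac1N\sum_{y\in\Z_N}\langle T_Nf_y,g_y\rangle.\]
The modulus of this sum is thus at most $\|T\|\,\|f\|_p\,\|g\|_\infty$.

By \eqref{eq:rs} we have $\|g\|_\infty\le\sqrt{2n}$. Furthermore, $|f(z)|=|D_n(hz/N)|$ and multiplication by $h$ permutes $\Z_N$, so
\[\|f\|_p^p=\frac1N\sum_{z\in\Z_N}|D_n(z/N)|^p.\]
This number does not depend on $a$ or $h$, and tends to $\|D_n\|_p^p$ as $N\to\infty$. Lemma \ref{lem:transfer}, applied with $T^k=T/n$ for every $k$, now gives
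\[\osc(\sigma(T))\le2\sqrt2\,\|T\|\,\|D_n\|_p/\sqrt n.\]
By \eqref{eq:dirichlet}, the right-hand side tends to $0$ as $n\to\infty$.
\end{proof}

\subsection{Spaces of operators without the Grothendieck property}

We first treat sums of matrix algebras.

\begin{corollary}\label{cor:sum}
Let $1\le p\le\infty$, $p\neq2$. There is a bounded operator from $\big(\bigoplus_{N\in\PP}\bB(\ell_p^N)\big)_{\ell_\infty}$ onto $c_0$ which vanishes on every sequence $\langle T_N\rangle$ with $\|T_N\|\to0$.
\end{corollary}
\begin{proof}
Transposition is a linear isometry of $\bB(\ell_p^N)$ onto $\bB(\ell_{p'}^N)$, where $1/p+1/p'=1$. We may thus assume that $p<2$. The space $E=\big(\bigoplus_{N\in\PP}\bB(L_p^N)\big)_{\ell_\infty}$ is contained in $\mM_p$, and the inclusion is a contraction. Let $S$ be the restriction of $\sigma$ to $E$. By Theorem \ref{thm:symbol} it satisfies condition (a) of Theorem \ref{thm:criterion} with $\delta=0$, and by \eqref{eq:conv} it satisfies condition (b). The operator $Q$ from that theorem is as required.
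\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Write $\ell_p=\big(\bigoplus_{N\in\PP}\ell_p^N\big)_{\ell_p}$ and let $P_N$ be the projection onto the $N$-th summand. The map
\[T\longmapsto\big\langle P_NT|_{\ell_p^N}\colon\ N\in\PP\big\rangle\]
is a contraction from $\bB(\ell_p)$ to the space in Corollary \ref{cor:sum}. It is onto, as block diagonal operators show. If $T$ is compact, then $\|P_NT\|\to0$. Composing with the operator from Corollary \ref{cor:sum}, we get a surjection of $\bB(\ell_p)$ onto $c_0$ which vanishes on $\kK(\ell_p)$.

If $Y$ is a complemented subspace of $X$, then compression maps $\bB(X)$ onto $\bB(Y)$. Since $L_p$ contains a complemented copy of $\ell_p$, the assertion about $\bB(L_p)$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Item (1) follows from Corollary \ref{cor:sum} by discarding the coordinates with non-prime indices.

For (2), let $Y=\big(\bigoplus_n\ell_p^n\big)_Z$. Every bounded sequence of operators on the summands defines a bounded block diagonal operator on $Y$. As in the previous proof, $\bB(X)$ maps onto $\bB(Y)$, which maps onto the space from (1).

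For (3), by taking adjoints we may assume that $1\le r\le p<2$. The group $G=\prod_{N\in\PP}\Z_N$ with its Haar measure is an atomless standard probability space, so we may use it in place of $[0,1]$. We identify functions on $\Z_N$ with functions on $G$ depending only on the $N$-th coordinate, and denote the corresponding conditional expectation by $\mathbb{E}_N$. For $T\in\bB(L_p(G),L_r(G))$ put
\[S(T)=\sigma\big(\langle\mathbb{E}_NT|_{L_p^N}\colon\ N\in\PP\rangle\big).\]
Then $S$ is a contraction, and $\osc(S(T))=0$ by Theorem \ref{thm:symbol}. Let $\mathbf1=(1,1,\ldots)\in G$. For a probability measure $\nu$ on $\Z$, the formula
\[Tf(z)=\sum_{d\in\Z}\nu(\{d\})f(z+d\mathbf1)\]
defines a contraction from $L_p(G)$ to $L_r(G)$, because $r\le p$. By \eqref{eq:conv} we have $S(T)=\widehat\nu$. Thus Theorem \ref{thm:criterion} applies with $\delta=0$.
\end{proof}

For real scalars, one complexifies each $T_N$ before taking the symbol, which at most doubles its norm, and one uses the functionals $\operatorname{Re}\varphi_q$ in Theorem \ref{thm:criterion}. Since the operators $K_N^\nu$ and the numbers $\alpha_q$ are real, the proofs are otherwise unchanged.

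Recall that a Banach space $E$ has \textit{property (V)} if every operator defined on $E$ which is not weakly compact is an isomorphism on some subspace isomorphic to $c_0$. All C*-algebras have this property by \cite{Pfi94}.

\begin{corollary}\label{cor:V}
For $1<p<\infty$, $p\neq2$, the spaces $\bB(\ell_p)$ and $\bB(L_p)$ do not have property (V).
\end{corollary}
\begin{proof}
Let $E$ be either space and let $Q\colon E\to c_0$ be a surjection. It is not weakly compact. Suppose that $Q$ is an isomorphism on a copy $Y$ of $c_0$. By Sobczyk's theorem $Q[Y]$ is complemented in $c_0$, so $Y$ is complemented in $E$. This is impossible, because $E$ is a dual space.
\end{proof}

\section{The quantitative Grothendieck property and Hilbert spaces}\label{sec:quant}

To prove Theorem \ref{thm:C} we need a substitute for \eqref{eq:dirichlet} and \eqref{eq:rs} in an arbitrary non-Hilbertian space. It is given by the following known consequence of Kwapie\'n's theorem \cite{Kwa72}, which asserts that a space of type $2$ and cotype $2$ is isomorphic to a Hilbert space. We include the argument.

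\begin{lemma}\label{lem:kwapien}
Let $X$ be a Banach space not isomorphic to a Hilbert space, and let $\delta>0$. Then there are $x_0,\dots,x_{n-1}\in X$ and signs $\eps_0,\dots,\eps_{n-1}$ such that
\[\Big\|\sum_ke_kx_k\Big\|_{L_2(\T;X)}=1\qquad\text{and}\qquad\Big\|\sum_k\eps_ke_kx_k\Big\|_{L_2(\T;X)}<\delta.\]
\end{lemma}
\begin{proof}
Suppose not. Then changing the signs of the coefficients of an $X$-valued trigonometric polynomial changes its $L_2$-norm by a factor of at most $1/\delta$. Averaging over the signs and using the contraction principle, we see that $\|\sum_ke_kx_k\|_{L_2(\T;X)}$ is uniformly equivalent to the Rademacher average of the vectors $x_k$.

The space $X$ does not contain the spaces $\ell_\infty^m$ uniformly. Otherwise a uniform bound for changes of signs would hold in every Banach space, whereas by \eqref{eq:rs} it fails for the vectors $x_k=e_k$ in $C(\T)$. By the theorems of Maurey and Pisier \cite{MP76}, $X$ therefore has finite cotype, and Rademacher and Gaussian averages in $X$ are uniformly equivalent.

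Let $\gamma_j$ be independent standard complex Gaussian variables. By their unitary invariance, we obtain a uniform equivalence
\[\Big\|\sum_jf_jx_j\Big\|_{L_2(\T;X)}^2\asymp\mathbb{E}\Big\|\sum_j\gamma_jx_j\Big\|^2\]
for all finite orthonormal systems $\langle f_j\rangle$ of trigonometric polynomials. By approximation it holds for all finite orthonormal systems in $L_2(\T)$. For disjointly supported $f_j$ the left-hand side equals $\sum_j\|x_j\|^2$. Hence $X$ has type $2$ and cotype $2$, which contradicts Kwapie\'n's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Assume that $X$ is not isomorphic to a Hilbert space and fix $\delta>0$. Let $x_k$ and $\eps_k$ be given by Lemma \ref{lem:kwapien}, and put $f=\sum_ke_kx_k$ and $f^\eps=\sum_k\eps_ke_kx_k$.

Take a simple function in $L_2(\T;X^*)$ which almost norms $f$, pass to one of its Fej\'er means, and rescale. This gives an $X^*$-valued trigonometric polynomial $g$ with $\|g\|_{L_2(\T;X^*)}\le2$ and $\int g(t)(f(t))\,dt=1$. We multiply $f$ by a suitable character and $g$ by its conjugate, and add zero coefficients if necessary. We may then assume that
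\[g=\sum_{k=0}^{n-1}e_{-k}x_k^*\qquad\text{and}\qquad\sum_{k=0}^{n-1}x_k^*(x_k)=1.\]

Identify $\ell_2(X)$ isometrically with $\big(\bigoplus_{N\in\PP}L_2(\Z_N;X)\big)_{\ell_2}$. For $T\in\bB(\ell_2(X))$ let $T_N$ be its $N$-th diagonal block. Define $T^k\in\mM_2$ and $S(T)\in L_\infty(\T)$ by
\[T_N^k\xi=x_k^*\circ T_N(\xi x_k)\quad(\xi\in L_2^N),\qquad S(T)=\sum_k\sigma(T^k).\]
Then $S$ is a bounded operator. We check the conditions of Theorem \ref{thm:criterion}.

Let $\nu$ be a probability measure on $\Z$, and let $T$ be the block diagonal contraction whose blocks are the operators $K_N^\nu$ acting on $X$-valued functions. Then $T^k=x_k^*(x_k)K^\nu$, so $S(T)=\widehat\nu$ by \eqref{eq:conv}. Thus (b) holds.

Now let $T$ be arbitrary. Fix a prime $N>n$ and $a,h\in\Z_N$ with $h\neq0$, and put
\[u=\sum_k\eps_k\chi_{a+kh}\,x_k,\qquad v=\sum_k\overline{\chi_{a+kh}}\,x_k^*.\]
As in the proof of Theorem \ref{thm:symbol}, the orthogonality of characters gives
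\[\sum_k\eps_km_N^{T^k}(a+kh)=\frac1{N^2}\sum_{y,z\in\Z_N}v_y(z)\big((T_Nu_y)(z)\big).\]
The modulus of this sum is at most $\|T\|\,\|u\|_2\,\|v\|_2$. We have $\|u(z)\|=\|f^\eps(hz/N)\|$ and $\|v(z)\|=\|g(hz/N)\|$. Hence $\|u\|_2\|v\|_2$ does not depend on $a$ or $h$, and tends to $\|f^\eps\|_2\|g\|_2\le2\delta$ as $N\to\infty$. By Lemma \ref{lem:transfer}, $\osc(S(T))\le4\delta\|T\|$.

Theorem \ref{thm:criterion} now yields a bounded sequence $\langle\varphi_q\rangle$ in $\bB(\ell_2(X))^*$ with $\delta_{w^*}\langle\varphi_q\rangle\le8\delta$ and $\delta_w\langle\varphi_q\rangle\ge1$. Since $\delta$ was arbitrary, $\bB(\ell_2(X))$ does not have the quantitative Grothendieck property.
\end{proof}

\section{Open questions}\label{sec:questions}

For $1<r<p<\infty$ the space $\bB(\ell_p,\ell_r)$ is reflexive by Pitt's theorem, and the case $r=p$ is decided by Theorem \ref{thm:A} and Pfitzner's theorem. Our method does not cover the remaining exponents, since for $p<r$ the operators $K_N^\nu\colon L_p^N\to L_r^N$ are not uniformly bounded.

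\begin{question}
Does $\bB(\ell_p,\ell_r)$ have the Grothendieck property for $1<p<r<\infty$?
\end{question}

In the proof of Theorem \ref{thm:C} the operator $S$ depends on $\delta$, so the argument does not produce a weak* null sequence.

\begin{question}
Assume that $\bB(\ell_2(X))$ has the Grothendieck property. Must $X$ be isomorphic to a Hilbert space?
\end{question}

Finally, the algebras considered in \cite{Kan13} and \cite{BKL19} contain complemented copies of $\ell_1$. Our proof does not provide such a copy.

\begin{question}
Does $\bB(\ell_p)$ contain a complemented copy of $\ell_1$ for some $1<p<\infty$?
\end{question}

\end{document}
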